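\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\bold}[1]{\medskip \noindent {\bf #1 }\nopagebreak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Id}{Id}

\title{Powers of interval exchanges and marked points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that distinct positive powers of almost every interval exchange that is not a rotation are spectrally disjoint, and that almost every translation flow in genus at least two is spectrally disjoint from all of its rescalings by factors other than $\pm1$. The mixing needed for this comes from the classification of marked points on translation surfaces.
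\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

This paper uses orbit closures of translation surfaces with marked points to answer questions in ergodic theory, beginning with the one below.

\bold{Disjointness of powers.} An interval exchange $T$ of $[0,1)$ is specified by a permutation $\pi$ of $d$ letters, which we assume to be irreducible, and a vector of lengths. ``Almost every'' refers to Lebesgue measure on the lengths. The permutation is a rotation if $\pi(i+1)\equiv\pi(i)+1 \pmod d$ for all $i$.

For a probability preserving map or flow, write $L^2_0$ for the functions of mean zero. A sequence of times is \emph{rigid} if the associated operators on $L^2$ tend strongly to the identity, and \emph{mixing} if they tend weakly to zero on $L^2_0$. Two systems are \emph{spectrally disjoint} if no non-zero bounded operator intertwines their actions on $L^2_0$. This implies that they are disjoint, that is, their only joining is the product measure.

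\begin{thm}\label{T:iet}
Suppose that $\pi$ is not a rotation. For almost every interval exchange $T$ with permutation $\pi$, and all integers $0<n<m$, there are integers $k_i$ such that $(mk_i)$ is rigid and $(nk_i)$ is mixing. In particular, $T^n$ and $T^m$ are spectrally disjoint.
\end{thm}

Chaika and Eskin \cite{CE} proved that distinct positive powers of almost every exchange of three intervals are disjoint. They posed the general problem, and the formulation with a rigid and a mixing sequence is also theirs. Theorem \ref{T:iet} settles it for every permutation. It has the following arithmetic consequence.

\begin{cor}\label{C:mult}
Suppose that $\pi$ is not a rotation. For almost every $T$, every point $p$, every continuous $f$ on $[0,1]$ of mean zero, and every multiplicative function $\chi$ with $|\chi|\leq 1$,
$$\sum_{k\leq N}\chi(k)f(T^kp)=o(N).$$
\end{cor}

\bold{Translation flows.} All translation surfaces will have area one, and $\varphi_t$ will denote the vertical flow. The analogue of a power of $T$ is a rescaled flow $\varphi_{at}$.

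\begin{thm}\label{T:flow}
Let $\cH$ be a component of a stratum of Abelian differentials of genus at least two. Almost every surface in $\cH$ has the following property: for every real $a\notin\Z$ there is a rigid sequence $(s_i)$ such that $(as_i)$ is mixing. In particular, $(\varphi_t)$ and $(\varphi_{at})$ are spectrally disjoint for every real $a\neq 0,\pm1$.
\end{thm}

The exceptional set here does not depend on $a$. If it is allowed to, we can also treat smaller orbit closures. By \cite{EM,EMM}, every $SL(2,\R)$ orbit closure $\cM$ is an affine invariant submanifold and carries a natural probability measure $\mu$. Call a surface \emph{primitive} if it has genus at least two and is not a translation cover of degree greater than one of another translation surface. Call $\cM$ primitive if almost all of its surfaces are. We allow these surfaces to have marked points, provided that the points move freely and independently in $\cM$. Components of strata of genus at least two are primitive.

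\begin{thm}\label{T:orbit}
Let $\cM$ be primitive and let $a\neq0,\pm1$. For almost every surface in $\cM$, the flows $(\varphi_t)$ and $(\varphi_{at})$ are spectrally disjoint. The same holds in almost every direction on any primitive Veech surface, such as the regular octagon.
\end{thm}

\bold{Marked points.} Apisa and Wright \cite{AW} showed that, except on torus covers, two marked points whose positions are tied together must move at the same speed. From this they deduced that all relations between marked points come from periodic points and covering maps. The theorems above are measurable versions of the statement about speeds. The link is the following result.

Given a surface $Z$ and a non-zero $w\in\R^2$, let $S_w:Z\to Z$ move each point along the straight segment of holonomy $w$. This map is defined almost everywhere and preserves area. Let $\kappa(Z,w)$ be the area of its set of fixed points. Set $g_t=\operatorname{diag}(e^t,e^{-t})$. When $g_tZ$ is close to a surface $Y$, we can identify the homology of $Y$ with that of $Z$.

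\begin{thm}\label{T:main}
Let $\cM$ be primitive, let $Y\in\cM$, and let $\Gamma\subset H_1(Y,\R)$ be a finite set of classes with non-zero holonomy. For almost every $Z\in\cM$ there are times $t_j\to\infty$ with $g_{t_j}Z\to Y$ such that the following holds for each $\gamma\in\Gamma$. If $w_j$ is the holonomy on $Z$ of the class that corresponds to $\gamma$ at time $t_j$, then
$$S_{w_j}-\kappa(Z,w_j)\Id\longrightarrow 0\qquad\text{weakly on }L^2_0(Z).$$
\end{thm}

For example, on a long cylinder that nearly fills a typical surface, going once around is rigid, while going halfway around is mixing. This fails on a torus, where $S_w$ preserves differences of points.

\bold{Context.} Almost every interval exchange has a rigid sequence tending to infinity \cite{V84}, and is weakly mixing if it is not a rotation \cite{AF}. Thus rigid and mixing sequences both exist. The difficulty is that weak mixing controls only a set of times of density one, and the multiples of the rigid times by a fixed fraction form a sparse set. Chaika \cite{Chaika} proved that almost every pair of interval exchanges is disjoint, by varying one of them independently of the other.

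Powers of special interval exchanges were studied by Bourgain \cite{Bourgain} and Ferenczi and Mauduit \cite{FM} in connection with Sarnak's conjecture. For the M\"obius function, Corollary \ref{C:mult} is already known: Kanigowski, Lema\'nczyk, and Radziwi\l\l{} \cite{KLR} proved it using rigidity and analytic number theory, without disjointness of powers. Disjointness of rescalings is known for several classes of special flows whose roof has a singularity, a slope, or an extra jump \cite{KLU,BK,BU}. Translation flows have none of these features. To our knowledge, even disjointness of $T$ and $T^2$ was open for almost every exchange with permutation $(4\,3\,2\,1)$.

The speed argument in \cite{AW} extends one of Hubert, Schmoll, and Troubetzkoy \cite{HST}, and marked points over strata of Abelian differentials were first classified by Apisa \cite{Apisa}. Theorem \ref{T:main} implies weak mixing for almost every surface in a primitive $\cM$, which is known by other methods \cite{AF,AD,ACF}. Theorems \ref{T:iet} and \ref{T:flow} also use the H\"older estimates for spectral measures in \cite{Forni,BS,AFS}.

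Our results do not apply to an arbitrary individual surface.

\begin{prob}
Does the conclusion of Theorem \ref{T:orbit} hold in almost every direction on every surface that is weakly mixing in almost every direction?
\end{prob}

\bold{Organization.} Theorem \ref{T:main} is proved in Section \ref{S:main} and applied to cylinders in Section \ref{S:cyl}, which yields Theorem \ref{T:orbit}. It does not apply directly to interval exchanges, because a constant roof function is not a typical one. After recalling some facts in Section \ref{S:background}, we reduce Theorems \ref{T:iet} and \ref{T:flow} to two propositions in Section \ref{S:reduction}. Section \ref{S:high} proves the one for higher genus, and Section \ref{S:torus} the one for genus one.

\section{Proof of Theorem \ref{T:main}}\label{S:main}

As usual, we work in a finite cover of the stratum that is a manifold, and regard $\cM$ as an abstract manifold immersed in it; see \cite{SY} for a discussion. The measure $\mu$ has full support and is ergodic for $g_t$. Let $\cM^{*k}$ be the space of surfaces in $\cM$ with $k$ additional labeled marked points. Its natural measure is $\mu$ on the base and the product of the area measures on the fibers. Set
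$$v_r=\begin{pmatrix}1&0\\ r&1\end{pmatrix}.$$

We need two known results. The first is \cite[Theorem 2.10]{EMM}, conjugated by a quarter turn.

\begin{thm}[Eskin-Mirzakhani-Mohammadi]\label{T:EMM}
Let $Y$ be a translation surface, possibly with marked points, and let $I\subset\R$ be a bounded interval. For every bounded continuous function $G$ on the orbit closure of $Y$,
$$\frac1{L|I|}\int_0^L\!\!\int_I G(g_{-t}v_rY)\,dr\,dt$$
tends to the integral of $G$ over the orbit closure as $L\to\infty$.
\end{thm}

The reference assumes that $G$ has compact support. This is equivalent, since the limit is a probability measure.

\begin{thm}[Apisa-Wright]\label{T:AW}
Let $Y$ be a primitive surface without marked points, with orbit closure $\cM$. Then $Y$ has at most one involution $\iota$ with derivative $-\Id$, and there is a finite set $P\subset Y$ with the following property. If $p_1,\ldots,p_k\notin P$ are distinct and no two of them are exchanged by $\iota$, then $(Y,p_1,\ldots,p_k)$ has dense orbit in $\cM^{*k}$.
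\end{thm}

Here $P$ consists of the zeros and the periodic points, and is finite by \cite{EFW}. To obtain this formulation, split the orbit closure of the marked surface into irreducible pieces. By \cite[Theorem 1.3 and Lemma 3.3]{AW}, a piece with more than one point lies in an orbit of $\iota$. So each piece is a single point that is not periodic, and hence moves freely.

\begin{lem}\label{L:four}
Let $\cM$ be primitive. For almost every $Y\in\cM$ and every $w\neq0$, the following hold.
\begin{enumerate}
\item For almost every pair $p,q\in Y$, the orbit of $(Y,p,q)$ is dense in $\cM^{*2}$.
\item For almost every pair $p,q$ of points not fixed by $S_w$, the orbit of $(Y,p,S_wp,q,S_wq)$ is dense in $\cM^{*4}$.
\end{enumerate}
\end{lem}

\begin{proof}
For almost every $Y$, the underlying unmarked surface is primitive and has dense orbit, and the points already marked on $Y$ satisfy the hypothesis of Theorem \ref{T:AW}. Add these points and their images under $\iota$ to $P$. The first claim is now immediate.

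For the second, recall that $S_w$ preserves area. So for almost every pair, all four points avoid $P$, and neither $p$ nor $S_wp$ is in the $\iota$ orbit of $q$ or $S_wq$. By assumption $S_wp\neq p$ and $S_wq\neq q$. Finally, the equation $S_wp=\iota p$ has only countably many solutions, since the two sides have derivatives $\Id$ and $-\Id$.
\end{proof}

\begin{rem}
The four points satisfy a linear equation: the segments from $p$ to $S_wp$ and from $q$ to $S_wq$ have equal holonomy. On tori this equation cuts out a closed invariant set. The argument of \cite{AW} shows why it cannot do so here. Colliding $S_wp$ with $q$, and $p$ with a zero, would leave two marked points, one moving twice as fast as the other. Each would have to reach $P$ whenever the other did. This is impossible when the faster one runs along a shortest segment between points of $P$.
\end{rem}

Call $f$ a \emph{test function} if it is a bounded continuous real function on $\cM^{*1}$ with mean zero on each surface. There is a countable family of test functions whose restrictions to every $Z\in\cM$ span a dense subspace of $L^2_0(Z)$. To obtain one, take a countable dense set of compactly supported functions and subtract their means on each surface. For test functions $f$ and $h$, set
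$$\Delta_{f,h}(Z,w)=\int_Z f\cdot(h\circ S_w)-\kappa(Z,w)\int_Z fh.$$
This is bounded independently of $Z$ and $w$.

\begin{lem}\label{L:variance}
Let $Y$ be as in Lemma \ref{L:four}. For every $w\neq0$ and every bounded interval $I$,
$$\lim_{L\to\infty}\frac1L\int_0^L\!\!\int_I\Delta_{f,h}(g_{-t}v_rY,\;g_{-t}v_rw)^2\,dr\,dt=0.$$
\end{lem}

\begin{proof}
Each $A\in SL(2,\R)$ gives an area preserving map $Y\to AY$ that conjugates $S_w$ to $S_{Aw}$. Let $F\subset Y$ be the fixed set of $S_w$, and let $b$ be the test function obtained from $fh$ by subtracting its mean on each surface. Then $\Delta_{f,h}(AY,Aw)=\Delta'(A)+\Delta''(A)$, where
\begin{align*}
\Delta'(A)&=\int_{Y\setminus F}f(A(Y,p))\,h(A(Y,S_wp))\,dp,\\
\Delta''(A)&=\int_F b(A(Y,p))\,dp.
\end{align*}
The function $G=f\otimes h\otimes f\otimes h$ on $\cM^{*4}$ has integral zero, and
$$\Delta'(A)^2=\iint_{(Y\setminus F)^2}G(A(Y,p,S_wp,q,S_wq))\,dp\,dq.$$
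Put $A=g_{-t}v_r$ and average over $t$ and $r$. By Lemma \ref{L:four} and Theorem \ref{T:EMM}, the average of the integrand tends to zero for almost every $(p,q)$. By dominated convergence, so does the average of $\Delta'(A)^2$. The same argument applies to $\Delta''(A)^2$, using $b\otimes b$ on $\cM^{*2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\cU'$ be a coordinate neighborhood of $Y$ on which each $\gamma\in\Gamma$ has non-zero holonomy $w_\gamma(\cdot)$. Let $\cU$ be a neighborhood of $Y$ with compact closure in $\cU'$. For $Y'\in\cU'$, define
$$D(Y',t)=\sum_{\gamma\in\Gamma}\sum_{f,h}c_{f,h}\,\Delta_{f,h}\big(g_{-t}Y',\;g_{-t}w_\gamma(Y')\big)^2.$$
Here $f$ and $h$ range over our countable family, and the weights $c_{f,h}>0$ are chosen so that the sum converges uniformly.

Choose an interval $I$ about $0$ with $v_{-r}\cU\subset\cU'$ for all $r\in I$. Along these short arcs, $w_\gamma(v_rY')=v_rw_\gamma(Y')$. Integrating Lemma \ref{L:variance} over $\cU'$ and using the invariance of $\mu$ under $v_r$, we get
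$$\frac1L\int_0^L\!\!\int_{\cU}D(Y',t)\,d\mu(Y')\,dt\longrightarrow0.$$
Substituting $Y'=g_tZ$, we see that the functions
$$Z\longmapsto\frac1L\int_0^L1_{\cU}(g_tZ)\,D(g_tZ,t)\,dt$$
tend to zero in $L^1(\mu)$, and so almost everywhere along a subsequence.

On the other hand, almost every orbit visits $\cU$ with frequency $\mu(\cU)>0$. Hence for almost every $Z$ there are arbitrarily large $t$ for which $g_tZ\in\cU$ and $D(g_tZ,t)$ is arbitrarily small. Letting $\cU$ run through a countable basis of neighborhoods of $Y$ gives times $t_j\to\infty$ with $g_{t_j}Z\to Y$ and $D(g_{t_j}Z,t_j)\to0$. The test functions span a dense subspace of $L^2_0(Z)$, so the theorem follows.
\end{proof}

\section{Cylinders and rescaled flows}\label{S:cyl}

We now specialize Theorem \ref{T:main} to multiples of a core curve.

\begin{cor}\label{C:cyl}
Let $\cM$ be primitive, and let $Y\in\cM$ have a vertical cylinder $C$ of circumference $c$. Suppose that $ac$ is not an integer multiple of the circumference of any vertical cylinder on $Y$. Then almost every $Z\in\cM$ contains cylinders $C_j$, with core curves of holonomy $(x_j,y_j)$, such that
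\begin{enumerate}
\item $y_j\to\infty$, $x_jy_j\to0$, and $\Area(C_j)\to\Area(C)$;
\item the sequence $(ay_j)$ is mixing for the vertical flow on $Z$;
\item $\varphi_{y_j}\to\kappa\Id$ weakly on $L^2_0(Z)$, for some $\kappa\geq\Area(C)$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{T:main} with $\Gamma=\{\gamma,a\gamma\}$, where $\gamma$ is the core curve of $C$. The cylinder $C$ persists on $g_{t_j}Z$ and gives a cylinder $C_j$ on $Z$. Its holonomy $w_j=(x_j,y_j)$ satisfies $(e^{t_j}x_j,e^{-t_j}y_j)\to(0,c)$. This proves (1).

Since $S_{w_j}$ fixes $C_j$, we may pass to a subsequence so that $\kappa(Z,w_j)$ converges to some $\kappa\geq\Area(C)$. For almost every point of $Y$, the segment of holonomy $(0,ac)$ starting there misses the singularities and has distinct endpoints. This condition is open in the surface, the point, and the holonomy. Hence $\kappa(Z,aw_j)\to0$.

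It remains to replace straight line maps by the vertical flow. The maps $S_{(x,y)}$ and $\varphi_y$ differ by a horizontal motion of length $|x|$, except at points from which a singularity is reached by a segment whose holonomy lies in the triangle with vertices $0$, $(0,y)$, $(x,y)$. These points have area $O(|xy|)$. By (1), $S_{w_j}-\varphi_{y_j}$ and $S_{aw_j}-\varphi_{ay_j}$ tend strongly to zero as operators. This gives (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:orbit}]
Exchanging the two flows and rescaling time, we may assume that $|a|<1$. Every surface has a cylinder \cite{M86}, so some $Y\in\cM$ has a vertical one. Let $C$ be a vertical cylinder on $Y$ of smallest circumference. Then Corollary \ref{C:cyl} applies. If a bounded operator $J$ on $L^2_0(Z)$ satisfies $J\varphi_t=\varphi_{at}J$, then taking weak limits along $t=y_j$ gives $\kappa J=0$.

The conclusion is unchanged when a lower triangular matrix is applied to $Z$, because this only rescales the vertical flow. So if it holds almost everywhere on a closed orbit, it holds for almost every rotation of each surface in that orbit.
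\end{proof}

\section{Background}\label{S:background}

This section sets up a common framework for translation flows and interval exchanges.

\subsection{Time changes.}
Let $\cH$ be a component of a stratum, with marked points allowed. From now on, marked points count as singularities. Call $X\in\cH$ \emph{generic} if its forward $g_t$ orbit equidistributes with respect to $\mu$. A generic surface has no vertical saddle connections, and its vertical flow is minimal and uniquely ergodic \cite{M92}.

Divide $X$ into finitely many rectangles with horizontal and vertical sides. Suppose that the vertical sides are contained in a finite union $V$ of vertical segments issuing from singularities, and include all the singularities in $V$. A \emph{clock} on $X$ is a positive function $\rho$ of integral one that is constant on each rectangle of such a decomposition.

A clock defines a flow $\Phi$, which moves upward with speed $1/\rho$ and preserves $\rho\,d\!\Area$. We write $U_sf=f\circ\Phi_s$. We will use two facts.
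\begin{itemize}
\item Travel time is measured by the form $\tau=\rho\,dy$. Near any point outside $V$, the function $\rho$ depends only on $y$. So $\tau$ is closed on $X\setminus V$, and within a rectangle that misses $V$ the flow takes horizontal segments to horizontal segments.
\item If $X$ is generic, then by unique ergodicity the time needed to traverse a vertical segment of length $L$ is $L+o(L)$, uniformly in the segment.
\end{itemize}

The clock $\rho=1$ gives the vertical flow. For an interval exchange $T$, Veech's zippered rectangles \cite{V82} give surfaces $X$ made of one rectangle over each exchanged interval. They lie in a component $\cH$ that depends only on $\pi$, whose genus we call the genus of $\pi$. The parameters of this construction are period coordinates, so for almost every $T$ we can choose $X$ to be generic. On each rectangle let $\rho$ be the reciprocal of the height. Then $\Phi$ is the suspension of $T$ with roof one.

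\subsection{Regularity of spectral measures.}
The spectral measure $\sigma_f$ is defined by $\langle U_sf,f\rangle=\int e^{2\pi is\xi}\,d\sigma_f(\xi)$. A finite measure $\nu$ is \emph{H\"older} if there are $K,\alpha>0$ with $\nu(I)\leq K|I|^\alpha$ for all intervals $I$.

\begin{thm}\label{T:holder}
Suppose that the genus is at least two.
\begin{enumerate}
\item \emph{(Forni \cite{Forni}, Bufetov-Solomyak \cite{BS})} For the vertical flow on almost every surface in a stratum, the spectral measure of each Lipschitz function is H\"older on every compact interval that does not contain $0$.
\item \emph{(Avila-Forni-Safaee \cite{AFS})} For almost every interval exchange, the spectral measure on $\R/\Z$ of each Lipschitz function of mean zero is H\"older.
\end{enumerate}
\end{thm}

The second statement follows, using the Fej\'er kernel, from the polynomial decay of Ces\`aro averages of correlations proved in \cite{AFS}. Permutations of genus one are called ``of rotation class'' there.

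Say that $f$ has \emph{H\"older spectrum} if $\sigma_f$ is absolutely continuous with respect to a countable sum of H\"older measures. Such functions form a closed subspace of $L^2$. If $f\neq0$ is one of them, there is a non-zero compactly supported H\"older measure $\nu\leq\sigma_f$.

\section{Proof of Theorems \ref{T:iet} and \ref{T:flow}}\label{S:reduction}

We first isolate the only possible obstruction. For $f\in L^2$, set
$$\delta_f(s)=\min_{|c|=1}\|U_sf-cf\|.$$
Rigid sequences are not required to be positive or to tend to infinity.

\begin{defn}
A function $f$ is \emph{$a$-locked} if $\delta_f(aH_k)\to0$ for every rigid sequence $(H_k)$.
\end{defn}

The next lemma is an instance of the Jacobs-de Leeuw-Glicksberg decomposition \cite{dLG}.

\begin{lem}\label{L:semigroup}
Let $E\subset L^2$ be a closed invariant subspace that contains no non-zero $a$-locked function. Then there is a rigid sequence $(H_k)$ such that $U_{aH_k}\to0$ weakly on $E$.
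\end{lem}

\begin{proof}
Let $\cW$ be the set of weak limits of $U_{aH_k}|_E$ along rigid sequences. The contractions of $E$ form a compact metrizable space in the weak operator topology, and $\cW$ is closed by a diagonal argument. Its elements commute, and it is closed under adjoints. It is also closed under products: if $W$ and $W'$ arise from $(H_k)$ and $(H'_k)$, then $WW'$ arises from $(H_k+H'_{l(k)})$ when $l(k)$ grows fast enough.

Let $(e_i)$ be dense in the unit ball of $E$. By lower semicontinuity, some $W\in\cW$ minimizes $\sum2^{-i}\|We_i\|^2$. Let $E'$ be the closure of its range. Every element of $\cW$ preserves $E'$, and by minimality is an isometry on it. The same is true of the adjoints, so $\cW$ restricts to an abelian group of unitary operators on $E'$. This group is strongly compact, since the weak and strong topologies agree on unitary operators.

If $E'\neq0$, the group has a common eigenvector $f$. Along any rigid sequence, each weak limit point of $U_{aH_k}f$ is then $cf$ with $|c|=1$, and so is a strong limit point. Thus $f$ is $a$-locked, a contradiction. Hence $W=0$.
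\end{proof}

The following two results rule out locked functions. We postpone their proofs to Sections \ref{S:high} and \ref{S:torus}.

\begin{prop}\label{P:high}
Let $X$ be a generic surface of genus at least two, with any clock, and let $a\notin\Z$. Then no non-zero function with H\"older spectrum is $a$-locked.
\end{prop}

On a generic torus, each component of $V$ is a segment through one marked point. Define the \emph{defect} of that point to be the integral of $\tau$ around the segment.

\begin{prop}\label{P:torus}
Let $X$ be a generic torus with marked points, with a clock for which some defect is non-zero. If $a\in(0,1)$ is rational, then every $a$-locked function has purely atomic spectral measure.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T:flow}]
Let $X$ be generic and satisfy Theorem \ref{T:holder}(1). Neither condition involves $a$. By ergodicity, spectral measures on $L^2_0$ have no atom at $0$, so every function in $L^2_0$ has H\"older spectrum. Proposition \ref{P:high} and Lemma \ref{L:semigroup} give the sequence $(s_i)$ for each $a\notin\Z$.

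If $JU_t=U_{at}J$ on $L^2_0$, then taking limits along $(s_i)$ gives $J=0$. If $a\neq0,\pm1$ is an integer, we use $1/a$ instead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:iet}]
Realize the suspension of $T$ with roof one by a clock on a generic surface $X$. View its phase space as $[0,1)\times[0,1)$, and let $E=L^2_0\otimes L^2$. This subspace is invariant, and $U_1$ acts on it by $T\otimes\Id$. Put $a=n/m$. We claim that, for almost every $T$, no non-zero function in $E$ is $a$-locked.

Suppose first that the genus is at least two. The spectral measure of $f\otimes h$ projects modulo one to a multiple of the spectral measure of $f$ under $T$. By Theorem \ref{T:holder}(2), it is H\"older when $f$ is Lipschitz of mean zero. So every function in $E$ has H\"older spectrum, and Proposition \ref{P:high} gives the claim.

Now suppose that the genus is one. By \cite{AF} we may assume that $T$ is weakly mixing. Then spectral measures on $E$ have no atoms, and every eigenfunction of $\Phi$ depends only on the second coordinate. If all defects were zero, $\tau$ would define a cohomology class on the torus. This class is not a multiple of $[dx]$, as one sees by closing up a long vertical segment. The periods of $(dx,\tau)$ would therefore form a lattice $\Lambda$. Integration would give a local homeomorphism $X\setminus V\to\R^2/\Lambda$ taking $\Phi$ to a linear flow. Its characters would pull back to eigenfunctions that locally separate points, a contradiction. So Proposition \ref{P:torus} gives the claim.

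By Lemma \ref{L:semigroup}, there is a rigid sequence $(H_i)$ with $U_{aH_i}\to0$ weakly on $E$. Since $\Phi$ has the circle $\R/\Z$ as a factor, the distance from $H_i$ to $\Z$ tends to zero. We may therefore take the $H_i$ to be integers and, after passing to a subsequence, congruent to each other modulo $m$. If $l(i)$ grows fast enough, the integers
$$k_i=(H_{l(i)}-H_i)/m$$
are such that $(mk_i)$ is rigid and $U_{nk_i}\to0$ weakly on $E$. This is the first assertion. If $J$ intertwines $T^n$ and $T^m$ on $L^2_0$, then it intertwines their $k_i$-th powers, and in the limit $J=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:mult}]
Let $T$ be uniquely ergodic and satisfy Theorem \ref{T:iet}. It is weakly mixing, since it has a mixing sequence. Fix $0<n<m$, and let $\lambda$ be a limit of the empirical measures of $(T^{nk}p,T^{mk}p)$. Every orbit of $T$ equidistributes, so both marginals of $\lambda$ are at most $m$ times Lebesgue measure. In particular, the discontinuities have measure zero, and $\lambda$ is invariant under $T^n\times T^m$. By ergodicity of the powers, the marginals are Lebesgue measure. By disjointness, $\lambda$ is their product. Hence
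$$\sum_{k\leq N}f(T^{nk}p)\overline{f(T^{mk}p)}=o(N).$$
The criterion of K\'atai \cite{Katai} and Bourgain-Sarnak-Ziegler \cite{BSZ} says that a bounded sequence with this property, for all distinct primes $n$ and $m$, is orthogonal to every multiplicative function bounded by one.
\end{proof}

\section{Proof of Proposition \ref{P:high}}\label{S:high}

Fix $X\in\cH$, a clock, and $a$ as in the proposition. We will show that a locked function has an approximate period at almost every scale, and then that this is incompatible with H\"older spectrum.

\begin{lem}\label{L:periods}
Let $f$ be $a$-locked and let $\e>0$. The set of $t>0$ for which there is $s\in[e^t,2e^t]$ with $\delta_f(s)<\e$ has density one.
\end{lem}

\begin{proof}
Suppose that the set $\mathcal B$ of remaining times has positive upper density. Since $X$ is generic, the measures obtained by pushing forward $dt/L$ on $\mathcal B\cap[0,L]$ under $t\mapsto g_tX$ have a non-zero limit point, which is at most $\mu$. Hence the limit points of $g_tX$, as $t\to\infty$ in $\mathcal B$, form a set of positive measure.

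The component $\cH$ contains a surface $Y$ consisting of one vertical cylinder \cite{KZ}; any marked points can be placed on its boundary. As $a\notin\Z$, Corollary \ref{C:cyl} applies to $Y$. We can therefore choose $t_k\to\infty$ in $\mathcal B$ so that $Z_k=g_{t_k}X$ converges to a surface $Z$ that has minimal vertical flow and contains cylinders $C_j$ as in that corollary, with $\Area(C_j)\to1$.

We regard $Z_k$ as the space $X$ with a different flat metric, and put $\Psi_s=\Phi_{e^{t_k}s}$, omitting the index $k$. For bounded $s$, the map $\Psi_s$ moves each point of $Z_k$ vertically by $s+o(1)$. On $Z_k$ the set $V$ shrinks toward the singularities. So each compact rectangle or cylinder immersed in $Z$ away from the singularities has, for large $k$, a counterpart on $Z_k$ that misses $V$. We denote it by the same letter.

\medskip\noindent\textbf{Step 1: There is a rigid sequence $(H_k)$ such that the graphs of $\Phi_{aH_k}$ on $Z_k$ equidistribute in $Z\times Z$.}

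By the graph of a map $S$ we mean the image of the area measure under $p\mapsto(p,Sp)$. Fix $j$, and let $H_{j,k}$ be the integral of $\tau$ along the core curve of $C_j$ on $Z_k$. Start at a point $p\in C_j$ not too near the boundary, move up by the vertical holonomy of the core curve, and return to $p$ horizontally. This loop is homotopic to the core curve in the complement of $V$, so its vertical part is traversed in time exactly $H_{j,k}$.

There are two consequences. First, outside a set whose area is small when $j$ and then $k$ are large, $\Phi_{H_{j,k}}$ moves points horizontally by $e^{-t_k}(|x_j|+o(1))$ in the metric of $X$. Second, $e^{-t_k}H_{j,k}\to y_j$ as $k\to\infty$, so the graph of $\Phi_{aH_{j,k}}$ on $Z_k$ converges to the graph of $\varphi_{ay_j}$ on $Z$. The latter graphs equidistribute as $j\to\infty$, because $(ay_j)$ is mixing. So we may take $H_k=H_{j(k),k}$, where $j(k)\to\infty$ slowly enough.

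\medskip\noindent\textbf{Step 2: $f$ has an approximate period along one trajectory.}

Fix $\eta>0$. Cover all of $Z$, except a set of area less than $\eta$, by finitely many squares $Q_i$ of side less than one, each of which is the bottom part of an immersed rectangle $Q_i^+$ of the same width and of height $4$ that misses the singularities. By minimality, a long enough vertical segment crosses the interior of every $Q_i$. Thickening it gives an embedded rectangle $R=[0,b]\times[0,L+4]$, with $b<1$, that misses the singularities and has the following property. Each vertical line of $R$ crosses the interior of each $Q_i$ from bottom to top, between heights $1$ and $L-1$. The same is true on $Z_k$ for large $k$.

Consider the boxes $B=[0,b]\times[0,0.1]$ and $B'=[0,b]\times[1.5,1.6]$ in $R$. By Step 1, the sets
$$A_k=\{p\in B:\Phi_{aH_k}p\in B'\}\subset Z_k$$
have area bounded away from zero.

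Choose continuous functions $f_k\to f$ in $L^2(X)$, with the convergence so slow that the oscillation of $f_k$ on segments of length $e^{-t_k}$ in $X$ tends to zero. Then $f_k$ varies by $o(1)$ along horizontal segments of length one in $Z_k$. Since $f$ is $a$-locked, there are constants $|c_k|=1$ with $\|U_{aH_k}f_k-c_kf_k\|\to0$. By Fubini's theorem and invariance of the measure, there are points $p_k\in A_k$ such that, with $p_k'=\Phi_{aH_k}p_k$,
$$\int_0^L|f_k(\Psi_sp_k')-c_kf_k(\Psi_sp_k)|^2\,ds\longrightarrow0.$$

Let $u_k$ be the time at which the $\Psi$ trajectory of $p_k$ reaches the height of $p'_k$ in $R$. For large $k$ we have $u_k\in[1,2]$. Because $R$ misses $V$, the points $\Psi_sp'_k$ and $\Psi_{s+u_k}p_k$ lie on a common horizontal segment of $R$ for all $s\in[0,L]$. Setting $D_k=|f_k\circ\Psi_{u_k}-c_kf_k|$, we conclude that
\begin{equation}\label{E:line}
\int_0^LD_k(\Psi_sp_k)^2\,ds\longrightarrow0.
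\end{equation}

\medskip\noindent\textbf{Step 3: The approximate period works on the whole surface.}

The map $\Psi_{u_k}$ takes horizontal segments of $Q_i$ to horizontal segments of $Q_i^+$. Hence $D_k$ varies by $o(1)$ along each horizontal segment of $Q_i$. The trajectory in \eqref{E:line} crosses all of these segments, and its speed is bounded above and below. So the integral of $D_k^2$ over each $Q_i$ tends to zero.

The complement of the squares has invariant measure at most $2\eta\max\rho$ for large $k$, and so does its image under $\Psi_{u_k}$. It follows that
$$\limsup_{k\to\infty}\delta_f(e^{t_k}u_k)\leq2\sup_A\|1_Af\|,$$
where $A$ ranges over sets of at most this measure. The right side is less than $\e$ when $\eta$ is small. This contradicts $t_k\in\mathcal B$.
\end{proof}

We finish with a counting argument of Erd\H{o}s-Kahane type; compare \cite{BS}.

\begin{proof}[Proof of Proposition \ref{P:high}]
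Suppose that $f\neq0$ is $a$-locked and has H\"older spectrum. Choose a non-zero compactly supported $\nu\leq\sigma_f$ with $\nu(I)\leq K|I|^\alpha$ for all intervals $I$. Let $\beta$ and then $\e$ be small positive numbers.

By Lemma \ref{L:periods}, we can choose $s_k\in[e^k,2e^{k+1}]$ and $\theta_k\in[0,1)$ for all $k\geq1$ so that
\begin{equation}\label{E:small}
\int|e^{2\pi i(s_k\xi-\theta_k)}-1|^2\,d\nu(\xi)<\e^2
\end{equation}
for a set of $k$ of density one. Let $n_k(\xi)$ be an integer nearest to $s_k\xi-\theta_k$. Call $k$ \emph{bad} for $\xi$ if these two numbers differ by at least $1/40$, in which case the integrand in \eqref{E:small} is at least $1/100$. If $\e$ is small in terms of $\beta$ and $\nu$, then Markov's inequality gives the following for all large $N$. The set $G_N$ of $\xi$ in the support of $\nu$ with at most $\beta N$ bad indices $k\leq N$ has $\nu(G_N)\geq\nu(\R)/2$.

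We count the sequences $(n_1,\ldots,n_N)$ that arise from $G_N$. There are $O(1)$ choices for $n_1$. Since $s_{k+1}/s_k<15$, the integer $n_{k+1}$ is within $8$ of
$$\frac{s_{k+1}}{s_k}(n_k+\theta_k)-\theta_{k+1},$$
and it is within $16/40<1/2$ if neither $k$ nor $k+1$ is bad. So $n_k$ leaves at most $17$ possibilities for $n_{k+1}$, and only one in the second case. The number of sequences is therefore at most
$$O(1)\cdot17^{2\beta N}\sum_{i\leq\beta N}\binom Ni,$$
which is $O(e^{\alpha N/2})$ if $\beta$ is small in terms of $\alpha$. Each sequence confines $\xi$ to an interval of length $e^{-N}$. Hence $\nu(G_N)=O(e^{-\alpha N/2})$, a contradiction.
\end{proof}

\section{Proof of Proposition \ref{P:torus}}\label{S:torus}

Theorem \ref{T:main} is false in genus one, but a defect can take its place. The use of a slit torus for this purpose follows Chaika and Eskin \cite{CE}.

Write $a=n/m$ with $0<n<m$, and let $z$ be a marked point with defect $r\neq0$. The defects sum to zero, so the other marked points have total defect $-r$. Let $Z$ be the torus whose lattice is spanned by $(1,0)$ and $w=(1/m,1)$, and let $J\subset Z$ be the horizontal segment from $0$ to $(1/m,0)$. Since $X$ is generic, there are times $t_k\to\infty$ such that $Z_k=g_{t_k}X$ converges to $Z$, the point $z$ converges to $(1/m,0)$, and all other marked points converge to $0$. On $Z_k$, the set $V$ lies in two discs that shrink to the endpoints of $J$.

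Let $N_k$ be the integral of $\tau$ over a loop on $Z_k$ that is in the class $w$ and misses $J$ and the two discs. After changing the sign of $r$ if necessary, the integral of $\tau$ over any loop in the class $\ell w$ that misses the discs is
$$\ell N_k+r\cdot(\text{signed number of upward crossings of }J).$$
Apply this to the loop in the class $\ell w$ that goes up from a point $p$ and then returns horizontally. The horizontal part has length $O(e^{-t_k})$ on $X$, and misses $J$ and the discs unless $p$ lies in a set of area $o(1)$.

On $Z$, each vertical lap shifts the horizontal coordinate by $-1/m$. So almost every trajectory crosses $J$ exactly once in $m$ laps. Taking $\ell=m$, we see that $H_k=mN_k+r$ is a rigid sequence.

In $n$ laps, a trajectory crosses $J$ once if it starts in the rectangle of height $n$ below $J$, and otherwise not at all. Let $A_k\subset Z_k$ be the corresponding rectangle, whose area tends to $a$. Up to sets of area $o(1)$, the map $\Phi_{nN_k}$ is close to the identity of $X$ off $A_k$, and $\Phi_{nN_k+r}$ is close to the identity on $A_k$. Thus for every $f\in L^2$,
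$$U_{nN_k}f-\big((1-1_{A_k})f+1_{A_k}U_{-r}f\big)\longrightarrow0.$$
For fixed $s$, the map $\Phi_s$ moves points of $Z_k$ by $O(e^{-t_k})$. So every weak limit of $1_{A_k}$ is invariant, and by ergodicity it is the constant $a$. Since $aH_k=nN_k+ar$, we conclude that
$$U_{aH_k}\longrightarrow U_{ar}\big((1-a)\Id+aU_{-r}\big)\qquad\text{weakly}.$$

If $f$ is $a$-locked, this limit preserves the norm of $f$. Then $|1-a+ae^{-2\pi ir\xi}|=1$ for $\sigma_f$-almost every $\xi$. Hence $\sigma_f$ is supported on $\frac1r\Z$, which proves the proposition. \qed

\end{document}
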